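\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Picard-Fuchs Uniformization in Several Variables]{Picard-Fuchs Uniformization in Several Variables: Integrality and Modularity of the Mirror Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

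\begin{abstract}
We prove that an irreducible mirror map of K3 type in three or more variables has integral coefficients if and only if it is modular. No family of varieties is assumed, only that the Yukawa coupling is algebraic. In fact every differential system of this kind has an integral holomorphic solution and is a Picard-Fuchs system, so that there are no accessory parameters. The cause is a linear algebra condition on the local monodromy at a single point. The condition also holds for systems of Calabi-Yau threefold type with a general cubic form in five or more variables. These are therefore rigid, when irreducible, and are factors of integral variations of Hodge structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lian and Yau explained the integrality of certain K3 mirror maps by showing that they are algebraic over the elliptic modular function, and were led in this way to their Mirror-Moonshine Conjecture \cite{LY}. Doran \cite{Dor} proved that the mirror map of any $M_n$-polarized pencil is commensurable with a Hauptmodul, and determined when it is a Hauptmodul itself. His method of {\em Picard-Fuchs uniformization} starts from a family of surfaces and the Torelli theorem. A mirror map, however, is defined by a differential equation alone. The question behind these works is whether modularity is the {\em only} source of integrality for equations of this type.

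In one variable the answer is yes for hypergeometric equations of order two, by Movasati and Shokri \cite{MS}. With a fourth singular point an accessory parameter appears. Zagier's search \cite{Zag} suggests that integrality is then very rare and, apart from degenerate cases, modular. This is unproved, as are the Bombieri-Dwork conjecture that equations with integral solutions come from geometry \cite{And} and its counterpart for Calabi-Yau operators \cite{vS}. In several variables, integrality theorems such as \cite{Dlg, GHHPS} start from explicit hypergeometric series or from geometry.

In this paper we answer the question in three or more variables. Let $Q$ be a nondegenerate complex quadratic form in $n$ variables, and let $q_i = z_i(1+\cdots)$ be a formal change of coordinates. We say that $z(q)$ is a {\em mirror map of K3 type} if the Yukawa coupling
$$Q(d\log q_1,\ldots,d\log q_n)$$
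is a multiple of a tensor algebraic in $z$. For $n\geq 3$ the functions $1$, $\log q_i$, $Q(\log q)$, multiplied by a power series $\omega_0$, then solve a linear system of rank $n+2$ with algebraic coefficients. Call a series {\em integral} if its coefficients lie in a finitely generated ring. Our main result (Theorems \ref{thint}, \ref{thPF} and \ref{thmod}) is the following.
\begin{quotation}
Let $z(q)$ be a mirror map of K3 type in $n\geq 3$ variables whose linear system is irreducible. Then $\omega_0$ is integral, and the system is a factor of the Picard-Fuchs system of a family of abelian varieties. The mirror map is integral if and only if, after a constant rescaling of the $q_i$, it is algebraic over the modular functions of an arithmetic subgroup of $O(2,n)$.
\end{quotation}

In \S\ref{secsys} we define Calabi-Yau systems of any weight and their mirror maps. In \S\ref{secliou} we introduce the {\em Liouville condition} on the residues at the point of maximal unipotent monodromy. For quadratic forms it is the infinitesimal version of Liouville's theorem on conformal maps, which is why $n\geq 3$ is needed. We show that it prevents denominators from appearing in Frobenius' method for $\omega_0$.

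In \S\ref{secmon} the same condition is applied to Higgs fields. It forces the system to be rigid and to be a factor of an integral variation of Hodge structure (Theorem \ref{thrigid}). In \S\ref{secK3} we specialize to K3 type. The monodromy is then defined over a totally real field $K$, and a comparison of congruences shows that integrality of the mirror map forces $K=\QQ$. Finally, in \S\ref{secgen} we verify the Liouville condition for threefolds with a general cubic form in at least five variables.

\begin{remark}
Our global tools are Mochizuki's theory of harmonic bundles and the integrality theorem of Esnault-Groechenig \cite{EG}, as extended by Klevdal-Patrikis \cite{KP}. The passage from rigid local systems to Shimura varieties follows the rank two work of Corlette-Simpson \cite{CS}; Zuo's factorization theorem \cite{Zuo} is another source of rigidity in high dimension. That nilpotent Higgs fields give rigidity is an idea of Simpson, Arapura and Klingler \cite{Si2, Ara, Kli}; see \cite{BDDM} for open varieties. The Liouville condition is a self-dual form of the ``trivial negative tangents'' of Iarrobino-Emsalem \cite{IE}. What is new here is that a condition at one boundary point controls both the denominators and the global monodromy. We do not settle the problem in one or two variables, nor the Mirror-Moonshine Conjecture itself.
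\end{remark}

\section{Calabi-Yau systems and the mirror map}
\label{secsys}

In this section we collect two elementary facts on integral series, and then define the differential systems to be studied. Throughout, $z=(z_1,\ldots,z_n)$ and $\theta_i=z_i\,\partial/\partial z_i$.

\subsection{Integral power series}

\begin{definition}
A series in $\CC[[z]]$ is {\em integral} if its coefficients lie in a finitely generated subring of $\CC$.
\end{definition}

For rational coefficients this means that they lie in some $\ZZ[1/N]$. Integral series form a ring. It is closed under inverses of units, rational powers of series with constant term one, composition, and inversion of coordinate changes.

Let $\OO\subset\CC[[z]]$ be the ring of algebraic power series. Finitely many elements of $\OO$ are regular functions on a connected affine \'etale neighborhood $(U,o)$ of the origin of $\mathbb{A}^n$. Spreading out $(U,o)$ over a finitely generated ring shows that they are integral. We need a variant of this theorem of Eisenstein.

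\begin{lemma}
\label{lemeis}
Let $R\subset\CC$ be finitely generated and let $F_1,\ldots,F_s$ lie in $R[u_1^{\pm1},\ldots,u_s^{\pm1}][[z]]$. If a tuple $u(z)$ of units of $\CC[[z]]$ solves $F=0$, and $\det(\partial F/\partial u)$ is nonzero at $u(z)$, then $u(z)$ is integral.
\end{lemma}
\begin{proof}
Let $k$ be the order of this determinant. Write $u=v+w$, with $v$ a polynomial and $w$ of order $>k$. Enlarge $R$ so that the entries of $v$ are units of $R[[z]]$. Expand $F(v+w)$ in $w$ and multiply by the adjugate of the Jacobian at $v$. We get $\Delta w=G(w)$, where $\Delta\in R[[z]]$ has order $k$ and $G\in R[[z,w]]^s$ has no terms linear in $w$. The part of degree $e+k$ expresses the product $\Delta_kw_e$ of homogeneous components through the $w_{e'}$ with $e'<e$. Invert in $R$ the lexicographically leading coefficient of $\Delta_k$. Division by $\Delta_k$ and induction on $e$ show that each $w_e$ has coefficients in $R$.
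\end{proof}

The next fact is a weak form of Dwork's lemma.

\begin{lemma}
\label{lemdwork}
Suppose that $h(0)=0$ and $\exp h\in R[[z]]$, and write $\theta_jh=\sum a_mz^m$. Then $a_m\in R$, and $a_{pm}\equiv a_m^p \bmod pR$ for every prime $p$.
\end{lemma}
\begin{proof}
Write $\exp h=\prod_{l\neq0}(1-b_lz^l)^{-1}$ with $b_l\in R$. Then $a_m=\sum_{kl=m}l_jb_l^k$. In the sum for $a_{pm}$, the terms with $p\nmid k$ have $p\mid l_j$. The other terms are congruent to the $p$th powers of the terms of $a_m$.
\end{proof}

\subsection{Systems with a point of maximal unipotent monodromy}

Let $C(t_1,\ldots,t_n)$ be a form of degree $d\geq2$. Let $S=\CC[x_1,\ldots,x_n]$ act by $x_i=\partial/\partial t_i$, let $I$ be the annihilator of $C$, and put
$$A=S/I=A_0\oplus\cdots\oplus A_d\ .$$
We always assume that $I_1=0$, and that for some fixed positive integers $\kappa_i$ the maps $(\sum\kappa_ix_i)^{d-2k}:A_k\to A_{d-k}$ are bijective for $2k\leq d$. For $d\leq3$ this just says that the Hessian of $C$ is not identically zero. For any tuple $(N_i)$ we write $N_\kappa=\sum\kappa_iN_i$.

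The formula $\langle a,b\rangle=(-1)^{k+1}(ab)(C)$, for $a\in A_k$ and $b\in A_{d-k}$, defines a nondegenerate $(-1)^d$-symmetric form on $A$. Let $G$ be its special orthogonal or symplectic group. The Lie algebra is graded, $\fg=\bigoplus\fg_j$, where $\fg_j$ maps $A_k$ to $A_{k-j}$. Multiplication by $x_i$ belongs to $\fg_{-1}$.

\begin{definition}
A {\em Calabi-Yau system of type $C$} is an integrable system
$$\theta_i\Phi=\Phi B_i\ ,\qquad B_i\in\fg\otimes\OO\ ,\qquad B_i(0)=x_i\ .$$
Integrability means that $\theta_iB_j-\theta_jB_i+[B_i,B_j]=0$.
\end{definition}

This is the shape of the Gauss-Manin connection at a large complex structure point, with $C$ the intersection form of the mirror. Frobenius' method gives a unique solution $\Phi=\exp(\sum x_i\log z_i)Y(z)$ with $Y$ holomorphic and $Y(0)=1$. It takes values in $G$. The {\em period vector} is
$$\varpi=\Phi\cdot1=\omega_0\Big(1+\sum t_ix_i+\cdots\Big)\ ,\qquad t_i=\log z_i+h_i(z)\ ,\qquad h_i(0)=0\ .$$

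\begin{definition}
The series $\omega_0$ is the {\em holomorphic solution}. The inverse $z(q)$ of the coordinate change $q_i=z_i\exp h_i$ is the {\em mirror map}.
\end{definition}

Choose $(U,o)$ on which the $B_i$ are regular, and put $X=U\setminus\{z_1\cdots z_n=0\}$. The system defines a local system on $X$, with monodromy group $\Gamma\subset G$. The local monodromies at $o$ have logarithms $L_i=2\pi\imath\,x_i$. We call the system and its mirror map {\em irreducible} if $\Gamma$ acts irreducibly on $A$. Every subgroup of finite index then acts irreducibly, because it acts semisimply and $A$ is indecomposable under the $L_i$. In particular the choice of $U$ does not matter.

\subsection{Mirror maps of K3 type}

A system is of {\em K3 type} if $C=Q/2$, with $Q=\sum Q_{ij}t_it_j$ nondegenerate. Then $x_ix_j=Q_{ij}e$ for a generator $e$ of $A_2$. We have $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$, and the $x_i$ span $\fg_{-1}$. Since $\varpi$ is isotropic, it equals $\omega_0\exp(t\cdot x)$, where $t\cdot x=\sum t_ix_i$. So $\omega_0^2\,Q(dt)=\langle d\varpi,d\varpi\rangle$ is algebraic. The converse is classical conformal geometry (cf.\ \cite{SY}), and shows that our definition agrees with the one in the introduction.

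\begin{proposition}
Let $n\geq3$ and let $t_i=\log z_i+h_i$, with $h_i\in\CC[[z]]$ and $h_i(0)=0$. If the ratios of the coefficients of $Q(dt)$ are algebraic, then the $t_i$ arise from a system of K3 type.
\end{proposition}
\begin{proof}
Use the coordinates $\log z_i$. Choose $\omega_0=1+\cdots$ so that one coefficient $g_{ij}$ of $g=\omega_0^2Q(dt)$, with $Q_{ij}\neq0$, is constant. Then all the $g_{ij}$ lie in $\OO$. Put $\varpi=\omega_0\exp(t\cdot x)$ and $\varpi_i=\theta_i\varpi$. Let $\nu$ be the isotropic vector orthogonal to the $\varpi_i$ with $\langle\varpi,\nu\rangle=-1$. Differentiating the inner products of this frame gives
$$\theta_i\varpi_j=\sum_k\Gamma_{ij}^k\varpi_k+g_{ij}\nu+P_{ij}\varpi\ ,\qquad\theta_i\nu=\sum_{j,k}P_{ij}g^{jk}\varpi_k\ ,$$
where $\Gamma_{ij}^k$ are the Christoffel symbols of $g$. The Gauss equation gives $\mathrm{Ric}(g)=-(n-2)P-(\tr_gP)g$, which determines $P$ when $n\geq3$. Hence $\Gamma_{ij}^k$ and $P_{ij}$ lie in $\OO$ and vanish at the origin. Now change the basis $(\varpi_i)$ by the matrix $(Q^{-1}g)^{-1/2}\in GL_n(\OO)$. Together with $\varpi$ and $\nu$, the new vectors are the columns of the required $\Phi$.
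\end{proof}

\begin{definition}
\label{defmod}
A mirror map of K3 type is {\em modular} if the following hold.
\begin{enumerate}
\item Some multiple $\lambda Q$ is rational of signature $(1,n-1)$, and the positive orthant lies in a component $\mathcal{C}$ of its positive cone.
\item For some constants $c_i$, put $2\pi\imath\,\tau_i=\log q_i+c_i$. Then the $z_j$, as functions of $\tau\in\DD=\mathbb{R}^n+\imath\,\mathcal{C}$, are algebraic over the field of modular functions for an arithmetic subgroup of the orthogonal group of $\lambda Q\perp(\text{hyperbolic plane})$.
\end{enumerate}
\end{definition}

This is modularity up to commensurability, in the language of \cite{Dor}. Nothing finer can follow from integrality, which is unaffected by algebraic changes of the coordinates $z$.

\section{The Liouville condition}
\label{secliou}

We now introduce the condition on which everything rests, and verify it for quadratic forms. We then draw two local consequences, one for connections and one for Higgs fields.

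\subsection{Definition and a criterion}

Let $\Lambda^\bullet$ be the exterior algebra on generators $\epsilon_1,\ldots,\epsilon_n$. On $\Lambda^\bullet\otimes\fg$ consider the Koszul differential $\delta=\sum\epsilon_i\wedge\ad x_i$.

\begin{definition}
The form $C$ satisfies the {\em Liouville condition} if
\begin{equation}
\label{eqL}
\fg_{j+1}\xrightarrow{\ \delta\ }\Lambda^1\otimes\fg_j\xrightarrow{\ \delta\ }\Lambda^2\otimes\fg_{j-1}
\end{equation}
is exact for every $j\geq0$.
\end{definition}

\begin{lemma}
\label{lemcrit}
Suppose that $I$ is generated by quadrics, and that every $S$-linear map $I\to A$ lowering degrees by two is zero. Then $C$ satisfies the Liouville condition.
\end{lemma}
\begin{proof}
Let $M=(M_i)\in\Lambda^1\otimes\fg_j$ satisfy $\delta M=0$. The operators $x_i'=x_i+\varepsilon M_i$ on $A[\varepsilon]/(\varepsilon^2)$ commute, and $1$ is a cyclic vector for them. For $f\in I$ write $f(x')\cdot1=\varepsilon\phi(f)$. The map $\phi:I\to A$ is $S$-linear and lowers degrees by $j+1$.

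We claim that $\phi=0$. For $j\geq2$ it kills $I_2$ for reasons of degree, and for $j=1$ we use the hypothesis. For $j=0$ and $f\in I_2$ we have $f(x')=\varepsilon\phi(f)$ as operators, with $\phi(f)$ a linear form. The left side is self-adjoint and the right side is skew, so both vanish.

Thus $f\mapsto f(x')\cdot1$ defines an automorphism $1+\varepsilon u$ of $A[\varepsilon]/(\varepsilon^2)$ carrying $x_i$ to $x'_i$. This says that $M_i=[u,x_i]$. The skew part of $u$ lies in $\fg_{j+1}$ and satisfies the same equations.
\end{proof}

To check the hypothesis on $\phi$, note that $\phi$ takes scalar values on $I_2$. Let $y,y',y''$ be variables. Applying $\phi$ to $yy'y''$ in two ways gives the rule
\begin{equation}
\label{eqrule}
yy',\ yy''\in I\ \text{ and }\ y'\neq y''\quad\Longrightarrow\quad\phi(yy')=\phi(yy'')=0\ .
\end{equation}

\begin{example}
\label{egquad}
Every nondegenerate quadratic form in $n\geq3$ variables satisfies the Liouville condition. The condition is invariant under linear changes of variables, so take $Q=\sum t_i^2$. Then $I$ is generated by the $x_ix_j$ and $x_i^2-x_j^2$ with $i\neq j$. The first are killed by \eqref{eqrule}. For the second, use a third index $k$ and the relation $x_k(x_i^2-x_j^2)=x_i(x_ix_k)-x_j(x_jx_k)$.
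\end{example}

\subsection{Integrality of the holomorphic solution}

Assume the Liouville condition. Choose a finitely generated ring $R\ni1/2$ over which $A$, its form, and the $\fg_j$ are defined and free. After a localization, the kernels, images and cokernels of the maps in \eqref{eqL} are free. Then \eqref{eqL} stays exact after tensoring with any $R$-module. We regard $m\in\ZZ^n$ as the element $\sum m_i\epsilon_i$ of $\Lambda^1$.

\begin{lemma}
\label{lemchain}
Let $M$ be an $R$-module, let $0\neq m\in\ZZ^n$, and let $j\geq0$. If $v\in\fg_j\otimes_RM$ and $\delta v=m\otimes w$ for some $w$, then $v=0$.
\end{lemma}
\begin{proof}
Absorbing a factor into $w$, we may assume that $m$ is primitive. Use descending induction on $j$. We have $\delta(m\otimes v)=-m\wedge\delta v=0$, so $m\otimes v=\delta v'$ with $v'\in\fg_{j+1}\otimes M$. By induction $v'=0$. Hence $m\otimes v=0$, and so $v=0$.
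\end{proof}

\begin{theorem}
\label{thint}
Consider a Calabi-Yau system whose type satisfies the Liouville condition. There is an integral $\Psi\in G(\CC[[z]])$, with $\Psi(0)=1$ and $\Psi$ preserving the line $A_0$, such that all the matrices
$$B_i'=\Psi^{-1}B_i\Psi+\Psi^{-1}\theta_i\Psi$$
take values in $\fg_{<0}$. In particular, the holomorphic solution $\omega_0$ is integral.
\end{theorem}
\begin{proof}
Enlarge $R$ to contain the coefficients of the $B_i$. We construct $\Psi$ over $R$, one monomial at a time. Suppose that the coefficients of $B=\sum\epsilon_i\otimes B_i$ in degrees $<k$ lie in $\Lambda^1\otimes\fg_{<0}$. Let $\beta$ be the coefficient of a monomial $z^m$ of degree $k\geq1$.

Brackets of coefficients of lower degree lie in $\fg_{\leq-2}$. Integrability therefore gives $m\wedge\beta+\delta\beta\equiv0$ modulo $\fg_{\leq-2}$. The commuting operators $m_i+\ad x_i$ act on $\fg/\fg_{\leq-2}$, and one of them is invertible over $\CC$, so their Koszul complex is exact. Hence there is $u=\sum_{j\geq-1}u_j$, with $u_j\in\fg_j$ having complex entries, such that
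$$\beta\equiv m\otimes u+\delta u\pmod{\fg_{\leq-2}}\ .$$
Let $\bar u_j$ be the image of $u_j$ in $\fg_j\otimes_R(\CC/R)$. Since $\beta$ is defined over $R$, we have $\delta\bar u_j=-m\otimes\bar u_{j-1}$ for all $j\geq0$. By Lemma \ref{lemchain}, $\bar u_j=0$ for $j\geq0$. Thus $u_+=\sum_{j\geq0}u_j$ is defined over $R$.

Apply the gauge transformation $(1-z^mu_+/2)(1+z^mu_+/2)^{-1}\in G(R[[z]])$, which preserves $A_0$. It replaces $\beta$ by $\beta-m\otimes u_+-\delta u_+\in\Lambda^1\otimes\fg_{<0}$, and changes no other coefficient of degree $\leq k$. The product of all these transformations converges to the required $\Psi$.

Finally, $\Phi\Psi$ is the Frobenius solution of the new system, so it takes values in $\exp\fg_{<0}$. Comparing components in $A_0$ gives $\Psi^{-1}\cdot1=\omega_0$.
\end{proof}

\begin{corollary}
\label{correg}
Such a system has regular singularities and quasi-unipotent local monodromy along the whole boundary of $X$.
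\end{corollary}
\begin{proof}
Spread out $(U,o)$ over $R$ with geometrically integral fibers. Modulo any maximal ideal of $R$, the system becomes strictly triangular over the completion at $o$. Its $p$-curvature is therefore nilpotent there, and hence on the whole fiber. This persists on pulling back to any curve. By Katz's theorem \cite[Theorem 13.0]{Kat}, a globally nilpotent connection on a curve has regular singular points and rational exponents.
\end{proof}

\subsection{Commuting deformations of the residues}

\begin{definition}
Let $N_1,\ldots,N_n\in\fg$ be commuting nilpotent elements, and let $W$ be the weight filtration of $\ad N_\kappa$ on $\fg$. We call $(N_i)$ a {\em Liouville tuple} if $\Gr^W_k=0$ for odd $k$, each $\ad N_i$ lowers $W$ by two, and the sequences \eqref{eqL} are exact when $\fg_j$ is replaced by $\Gr^W_{2j}$ and $x_i$ by $N_i$.
\end{definition}

For $N_i=L_i$ we have $W_{2j}=\fg_{\leq j}$, by our assumption on $\kappa$. So $(L_i)$ is a Liouville tuple when $C$ satisfies the Liouville condition.

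\begin{lemma}
\label{lemnilp}
Let $\Theta_1,\ldots,\Theta_n\in\fg[[z]]$ commute, and suppose that $(\Theta_i(0))$ is a Liouville tuple. Then every linear combination of the $\Theta_i$ is nilpotent.
\end{lemma}
\begin{proof}
By the Jacobson-Morozov theorem, $W$ is split by a Lie algebra grading, which we again write as $\bigoplus\fg_j$. Since $\fg$ has no center, $\Theta_i(0)\in\fg_{<0}$. Suppose that all coefficients of $\Theta$ in degrees $<k$ lie in $\fg_{<0}$. Let $\beta_j\in\Lambda^1\otimes\fg_j$ be the highest component of the coefficient of a monomial $z^m$ of degree $k$. If $j\geq0$, commutativity gives $\delta\beta_j=0$, so $\beta_j=\delta u$ with $u\in\fg_{j+1}$. Conjugation by $\exp(z^mu)$ removes this component. Repeating, we conjugate all the $\Theta_i$ into $\fg_{<0}[[z]]$.
\end{proof}

\section{Rigidity of the monodromy}
\label{secmon}

In this section we pass from the point $o$ to the whole of $X$. We fix an irreducible Calabi-Yau system whose type satisfies the Liouville condition, and a normal crossing compactification of $X$ containing $U$. We first produce Hodge structures, and then use them to prove rigidity and integrality.

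\subsection{Harmonic bundles}

A hermitian metric splits a flat connection as $D=D_u+\Theta+\Theta^*$, with $D_u$ unitary and $\Theta$ of type $(1,0)$. When the metric is pluriharmonic, $\Theta$ is a Higgs field for the holomorphic structure $D_u^{0,1}$, and
$$D_\zeta=D_u+\zeta\Theta+\bar\zeta\Theta^*$$
is flat for all $|\zeta|=1$. The metric is {\em tame and pure imaginary} if the eigenvalues of $\Theta$ have at most logarithmic poles at the boundary, with imaginary residues. This holds in particular when $\Theta$ is nilpotent.

\begin{theorem}[Mochizuki \cite{Mo1, Mo2}]
\label{thmoch}
\mbox{}
\begin{enumerate}
\item An irreducible local system on $X$ has a tame pure imaginary pluriharmonic metric, unique up to a constant factor.
\item For a tame pure imaginary harmonic bundle, the local monodromy at $o$ is unipotent if and only if the Higgs bundle has nilpotent residues and trivial parabolic structure there. It then extends across $o$ as a logarithmic Higgs bundle, compatibly with duals, tensor products and direct summands.
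\item In the situation of (2), let $N_i$ be the logarithms of the local monodromies and let $R_i$ be the residues of the Higgs field at $o$. Each $N_i$ lowers the weight filtration of $N_\kappa$ by two, and likewise for $R_i$ and $R_\kappa$. The two associated graded $S$-modules are isomorphic.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 1.1]{Mo2}, which refines work of Jost and Zuo. Part (2) is in \cite{Si1} and \cite[\S4]{Mo1}. Part (3) is the limiting mixed twistor theorem of \cite{Mo1}, together with the constancy of the weight filtration on the positive cone, proved in the same paper. In detail, the two spaces are fibers of one filtered bundle on $\mathbb{P}^1$, whose $k$th graded piece is a sum of line bundles of degree $k$. The two tuples come from morphisms to its twist by degree two. On the graded pieces these are constant matrices.

\subsection{Hodge structures}

\begin{proposition}
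\label{propvhs}
The traces of $\Gamma$ generate a totally real number field, over which $\Gamma$ and a multiple of $\langle\ ,\ \rangle$ can be defined. Each Galois conjugate of the local system underlies a real variation of Hodge structure of weight $d$, polarized by this form up to sign. Its Hodge numbers are the $\dim A_k$, and its limit at $o$ is of Hodge-Tate type.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the set of irreducible representations of $\pi_1(X)$ in the isometry group of $A$ whose local monodromies at $o$ are unipotent, with logarithms forming a Liouville tuple. Up to isomorphism, $\Sigma$ is stable under $\mathrm{Aut}(\CC)$. It contains our representation.

{\em The Higgs fields are nilpotent.} Give a member of $\Sigma$ the metric of Theorem \ref{thmoch}. By uniqueness, the bilinear form identifies this metric with a multiple of its dual. So $D_u$ preserves the form, and $\Theta$ and $\Theta^*$ are skew. By part (2), in a suitable frame near $o$ we have $\Theta=\sum\Theta_i(z)\,dz_i/z_i$, with commuting holomorphic $\Theta_i(z)\in\fg$. Apply part (3) to the bundle of skew endomorphisms. It shows that $(\Theta_i(0))$ is a Liouville tuple. By Lemma \ref{lemnilp}, $\Theta$ is nilpotent near $o$, and hence on all of $X$.

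{\em The traces are algebraic.} On a disc, the norm of a nilpotent Higgs field of a harmonic bundle is bounded by a multiple of the Poincar\'e metric, with a constant depending only on the rank \cite[\S2]{Si1}. As $D_u$ is unitary, the trace of each fixed loop is therefore bounded on $\Sigma$. A transcendental number has an unbounded orbit under $\mathrm{Aut}(\CC)$, so all these traces are algebraic.

{\em Each member is a complex variation of Hodge structure.} For $\zeta$ near $1$ the connection $D_\zeta$ is irreducible, preserves the form, and has Higgs field $\zeta\Theta$. By parts (2) and (3) it belongs to $\Sigma$. Its traces are algebraic and continuous in $\zeta$, hence constant, so $D_\zeta\simeq D$. By uniqueness of the metric, there is a unitary $D_u$-parallel automorphism carrying $\zeta\Theta$ to $\Theta$. If $\zeta$ is not a root of unity, its eigenspaces give a polarized Hodge decomposition, as in \cite[Lemma 4.1]{Si2}.

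{\em Fields of definition.} Each member of $\Sigma$ thus preserves both a bilinear and a hermitian form, so its traces are real. As $\Gamma$ is finitely generated, its trace field $E$ is a totally real number field. The $E$-span of $\Gamma$ is a central simple algebra of degree $\dim A$. It contains the rank one operator $L_\kappa^d$, so it is split, and the representation is defined over $E$. The invariant bilinear form is unique up to a scalar, so a multiple of it is defined over $E$. On an irreducible local system the Hodge decomposition is unique up to a shift \cite[1.13]{Del}. It is therefore reversed by complex conjugation. So each conjugate is a real variation, polarized by the invariant form up to sign.

{\em The limit.} Consider the limiting mixed Hodge structure at $o$ \cite{Sch, CKS}. Its top graded piece is a real line, and generates the other pieces under the $L_i$, which have type $(-1,-1)$. Hence it is of Hodge-Tate type, with graded pieces of dimensions $\dim A_k$. After a Tate twist the weight is $d$.
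\end{proof}

\subsection{Rigidity and integrality}

The following argument is in the spirit of Nori's connectivity theorem \cite{Nor}.

\begin{proposition}
\label{propH1}
The adjoint local system satisfies $H^1(X,\fg)=0$.
\end{proposition}
\begin{proof}
By Proposition \ref{propvhs} and Corollary \ref{correg}, $\fg$ is a polarized real variation of weight zero with quasi-unipotent local monodromy. So $H^1(X,\fg)$ has a real mixed Hodge structure with weights $\geq1$, whose Hodge filtration comes from that of the de Rham complex \cite{Sai}. By Hodge symmetry it suffices to show that $F^1H^1=0$. Since $X$ is affine, a class in $F^1$ is represented by a closed algebraic one-form $\eta$ with values in $F^0\fg$.

The connection induces complexes of vector bundles
$$\Gr_F^{j+1}\fg\longrightarrow\Omega^1\otimes\Gr_F^j\fg\longrightarrow\Omega^2\otimes\Gr_F^{j-1}\fg\ .$$
With logarithmic forms they extend across $o$. There the limit is of Hodge-Tate type, so $\Gr_F^j=\Gr^W_{2j}$ and the fibers are the sequences \eqref{eqL}. Hence the complexes with $j\geq0$ are exact on a nonempty affine open set $X_0\subset X$.

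On $X_0$, a closed form with values in $F^j$, $j\geq0$, can thus be changed by an exact form so as to take values in $F^{j+1}$. Repeating this shows that $\eta$ is exact on $X_0$. Restriction to $X_0$ is injective on $H^1$, because $\pi_1(X_0)\to\pi_1(X)$ is onto.
\end{proof}

\begin{theorem}[Klevdal-Patrikis \cite{KP}, Theorem 1.2]
\label{thKP}
Let $G$ be connected and semisimple, and let $\rho:\pi_1(X)\to G(\CC)$ have quasi-unipotent local monodromy and image in no proper parabolic subgroup. If $H^1(X,\fg)=0$, then $\rho$ is conjugate to a representation over the ring of integers of a number field.
\end{theorem}

Their hypothesis is weaker, since it concerns only the intersection cohomology subspace of $H^1(X,\fg)$. We obtain our general result.

\begin{theorem}
\label{thrigid}
Consider an irreducible Calabi-Yau system whose type satisfies the Liouville condition. It has regular singularities, its holomorphic solution is integral, and its monodromy has no nontrivial infinitesimal deformation in $G$. The monodromy preserves a lattice over the integers of a totally real number field. The system is a direct factor of a polarized variation of $\ZZ$-Hodge structure.
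\end{theorem}
\begin{proof}
Only the last two assertions remain. By Theorem \ref{thKP} the traces of $\Gamma$ lie in the ring of integers $\ZZ_E$ of $E$. Hence the $\ZZ_E$-span of $\Gamma$ is an order, and preserves a lattice. Viewed over $\ZZ$, this lattice underlies the direct sum of the conjugate variations. To polarize it, multiply the form by an element of $E$ with suitable signs and take the trace to $\QQ$.
\end{proof}

\section{K3 case: integrality and modularity}
\label{secK3}

We now fix an irreducible system of K3 type in $n\geq3$ variables. By Example \ref{egquad}, all the preceding results apply. We first map $X$ to a Shimura variety. Next we show that certain products of conjugate mirror maps are always integral. Comparing these with the given mirror map yields the modularity criterion.

\subsection{The conjugate period maps}

\begin{lemma}
\label{lemdense}
The group $\Gamma$ is Zariski dense in $G=SO_{n+2}$.
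\end{lemma}
\begin{proof}
The Lie algebra $\mathfrak{h}$ of the closure is reductive and contains $\fg_{-1}$. Let $\mathfrak{h}'$ be an $\mathfrak{h}$-invariant complement in $\fg$. If nonzero, $\mathfrak{h}'$ contains a nonzero vector killed by $\fg_{-1}$. But $\fg_{-1}$ is its own centralizer.
\end{proof}

Choose a subgroup $\Gamma_0\subset\Gamma$ of finite index whose trace field $K$ is as small as possible. As in \S\ref{secmon}, $\Gamma_0$ preserves a quadratic space $V$ over $K$ with $V\otimes_K\CC=A$, and a lattice in $V$. We scale the form so that $V^\sigma$ has signature $(2,n)$ for every $\sigma:K\to\mathbb{R}$. Write $\iota$ for the given embedding.

The $L_i$ act on $V$. Let $v_\infty\in V$ span the image of $L_\kappa^2$, and choose an isotropic $v_0\in V$ not orthogonal to it. The $L_iv_0$ are a basis of the orthogonal complement of this hyperbolic plane, with Gram matrix a multiple of $Q$. The map
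$$\tau\longmapsto\exp\Big(\sum\tau_iL_i\Big)v_0$$
identifies a tube domain $\DD^\sigma\subset\CC^n$ with the component of the period domain of $V^\sigma$ which receives its period map $\tau^\sigma$. Since the limit is of Hodge-Tate type, the nilpotent orbit theorem \cite{Sch} gives, near $o$,
\begin{equation}
\label{eqtau}
2\pi\imath\,\tau_i^\sigma=\log z_i+c_i^\sigma+h_i^\sigma(z)\ ,
\end{equation}
with $c_i^\sigma$ constant, $h_i^\sigma$ holomorphic and $h_i^\sigma(0)=0$.

The period vector $\varpi$ need not span the Hodge line of $V^\iota$, so $h_i$ may differ from $h_i^\iota$. The difference is controlled by Theorem \ref{thint}.

\begin{lemma}
\label{lemdiff}
The series $h_i^\iota-h_i$ are integral.
\end{lemma}
\begin{proof}
By Corollary \ref{correg}, the trivial bundle carrying our system has the regular singular algebraic structure. Near $o$ it is Deligne's canonical extension, since the residues are nilpotent. The Hodge line is algebraic and extends as a subbundle across $o$ \cite{Sch}. So it is spanned by a section $s\in A\otimes\OO$. As the limit is of Hodge-Tate type, the component of $s$ in $A_0$ is a unit.

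In Theorem \ref{thint} we have $\Phi\Psi=\exp(t\cdot x)$. The vector $\Psi^{-1}s$ is integral and isotropic, so it is a unit times $\exp(b\cdot x)$ with $b$ integral. Thus $\Phi s$ is proportional to $\exp((t+b)\cdot x)$, and $h^\iota=h+b-b(0)$.
\end{proof}

\subsection{Kuga-Satake varieties and theta constants}
\label{ssKS}

We recall the Kuga-Satake construction \cite[Chapter 4]{Huy} in the coordinates $\tau$. It depends only on $V$, $v_0$ and the $L_i$. Let $Cl^+\oplus Cl^-$ be the Clifford algebra of $V$, with reversal $*$, and regard $H=Cl^+$ as a $\QQ$-vector space. A point of $\prod\DD^\sigma$, given by isotropic vectors $w^\sigma$, defines a weight one Hodge structure on $H$ with $F^1=\bigoplus w^\sigma Cl^-_\sigma$. Here $Cl^-_\sigma=Cl^-\otimes_{K,\sigma}\CC$. It is polarized by
$$\psi(y,y')=\mathrm{Tr}_{K/\QQ}\big(\varepsilon\tr(f_1f_2y^*y')\big)\ ,$$
where $f_1,f_2\in V$ are orthogonal and totally positive, and $\varepsilon\in K$ has suitable signs.

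The subspaces $H_0=v_0Cl^-$ and $H_\infty=v_\infty Cl^-$ are complementary Lagrangians. The spin lift $\tilde L_i$ of $L_i$ is a scalar multiple of the Clifford product $v_\infty(L_iv_0)$. It kills $H_\infty$ and maps $H_0$ into $H_\infty$, and $\tilde L_\kappa$ does so bijectively because $L_\kappa v_0$ is anisotropic. Hence $F^1$ is the graph of the map $H_0\otimes\CC\to H_\infty\otimes\CC$ given on the $\sigma$-component by $\sum_i\tau_i^\sigma\tilde L_i$. In a rational symplectic basis adapted to $H_0\oplus H_\infty$, the period matrix is therefore linear:
\begin{equation}
\label{eqZ}
Z(\tau)=\sum_\sigma\sum_i\tau_i^\sigma\,\sigma(\nu_i)\ ,
\end{equation}
with symmetric matrices $\nu_i$ over $K$. The map $Z$ is injective, so the vectors $((\nu_1)_{jk},\ldots,(\nu_n)_{jk})$ span $K^n$ over $\QQ$.

Give $H$ the lattice spanned by this basis. A sufficiently small arithmetic subgroup of the spin group acts on it through Igusa's theta group $\Gamma(4,8)$, and maps isomorphically onto a torsion-free arithmetic subgroup $\Gamma'\subset SO(V)$. The variety $\mathcal{S}=\Gamma'\backslash\prod\DD^\sigma$ then carries an abelian scheme, and quotients of theta constants of $Z(\tau)$ are rational functions on $\mathcal{S}$.

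\begin{theorem}
\label{thPF}
Consider an irreducible system of K3 type in $n\geq3$ variables. There are a finite \'etale cover $X'\to X$ and a morphism $X'\to\mathcal{S}$ under which the system is the pullback of the standard local system $V^\iota\otimes\CC$. In particular it is a direct factor of the Gauss-Manin connection of an abelian scheme over $X'$.
\end{theorem}
\begin{proof}
Since $\Gamma_0$ preserves a lattice, $\Gamma_0\cap\Gamma'$ has finite index in $\Gamma$. Let $X'$ be the corresponding cover. The period maps $\tau^\sigma$ give a holomorphic map $X'\to\mathcal{S}$, which is algebraic by Borel's theorem \cite{Bor}. The map sending $v$ to $(y\mapsto vyf_1)$ embeds $V$ equivariantly in the semisimple local system $\mathrm{End}(H)\simeq H\otimes H$. The latter is a summand of the second cohomology of the fiber square of the abelian scheme.
\end{proof}

The next lemma also follows from the degeneration theory of Mumford and Faltings-Chai. We give a direct proof.

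\begin{lemma}
\label{lemtheta}
Let $(\tau^\sigma)$ be a map of the form \eqref{eqtau} from a punctured polydisc to $\prod\DD^\sigma$. Suppose that the quotients of theta constants of $Z(\tau)$ are algebraic functions of $z$. Then
$$\exp\Big(\sum_\sigma\sigma(\alpha)h_i^\sigma\Big)$$
is integral for every $\alpha\in K$ and every $i$.
\end{lemma}
\begin{proof}
By \eqref{eqZ}, $2\pi\imath Z=\sum M_i\log z_i+Z'(z)$, with $M_i=\mathrm{Tr}_{K/\QQ}\nu_i$ rational and $Z'$ holomorphic. Since $\mathrm{Im}\,Z>0$, each $M_i$ is positive semidefinite. As $M_\kappa$ is invertible, $\sum M_i$ is positive definite. Let $r$ be the size of $Z$. The theta constants are
$$\vartheta_\xi=\sum_{y\in\ZZ^r+\xi'}\exp\big(\pi\imath\,{}^tyZy+2\pi\imath\,{}^ty\xi''\big)\ ,\qquad\xi',\xi''\in\{0,\tfrac12\}^r\ .$$
Put $u_{jk}=\exp(Z'_{jk}/8)$ for $j\leq k$, and $z_i=w_i^N$ with $N$ sufficiently divisible. Each term is a fourth root of unity, times a monomial in $w$, times a Laurent monomial in $u$. Only finitely many terms have a given degree in $w$. Treating the $u_{jk}$ as independent variables, we get
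$$\vartheta_\xi(w,u)\in\ZZ[\imath][u^{\pm1}][[w]]\ ,\qquad\vartheta_0(0,u)=1\ .$$

By hypothesis $f_\xi=(\vartheta_\xi/\vartheta_0)(w,u(w))$ is an algebraic power series, so it is integral. The quotients $\vartheta_\xi/\vartheta_0$ immerse the part of Siegel space where $\vartheta_0\neq0$ \cite[Chapter V]{Igu}. We can therefore choose $r(r+1)/2$ of the equations $\vartheta_\xi(w,u)=f_\xi(w)\vartheta_0(w,u)$ whose Jacobian in $u$ is nonzero at $u(w)$. By Lemma \ref{lemeis}, every $\exp Z'_{jk}$ is integral. By the spanning property after \eqref{eqZ}, $\sum\sigma(\alpha)h_i^\sigma$ is a rational linear combination of the $Z'_{jk}-Z'_{jk}(0)$.
\end{proof}

\subsection{The modularity criterion}

\begin{theorem}
\label{thmod}
An irreducible mirror map of K3 type in $n\geq3$ variables is integral if and only if it is modular. In that case $K=\QQ$, and $\varpi$ spans the Hodge line.
\end{theorem}
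\begin{proof}
Note that $z(q)$ is integral exactly when all the $\exp h_i$ are.

Suppose that the mirror map is modular. Apply the construction of \S\ref{ssKS} to the rational quadratic space in Definition \ref{defmod}. The field of modular functions has transcendence degree $n$, and the $n$ independent functions $z_j$ are algebraic over it. So modular functions are algebraic in $z$. Lemma \ref{lemtheta}, over $\QQ$, shows that the $\exp h_i$ are integral.

Conversely, suppose that the $\exp h_i$ are integral. We first show that
\begin{equation}
\label{eqh}
h_i^\sigma=h_i\quad\text{for all $\sigma$ and $i$}\ .
\end{equation}
Let $\tilde K$ be the Galois closure of $K$, and let $\alpha$ run through an integral basis of $K$. Lemma \ref{lemtheta} applies to the period maps, by Theorem \ref{thPF}. Using also Lemma \ref{lemdiff}, choose a finitely generated ring $R$ containing the coefficients of
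$$\exp h_i\ ,\qquad\exp\Big(\sum_\sigma\sigma(\alpha)h_i^\sigma\Big)\ ,\qquad h_i^\iota-h_i\ .$$
We may assume that $R$ contains the integers of $\tilde K$ and that the matrix $(\sigma(\alpha))$ is invertible over $R$.

Fix $i$ and $j$, and let $a_m$ and $a_m^\sigma$ be the coefficients of $\theta_jh_i$ and $\theta_jh_i^\sigma$. By Lemma \ref{lemdwork} they lie in $R$. Let $\mathfrak{p}$ be an unramified prime of $\tilde K$ above $p$, with Frobenius element $\varphi$. The three series above give, in order, the following congruences modulo $\mathfrak{p}R$:
$$a_{pm}\equiv a_m^p\ ,\qquad\sum_\sigma\sigma(\alpha)\,a^\sigma_{pm}\equiv\sum_\sigma\varphi\sigma(\alpha)\,(a_m^\sigma)^p\ ,\qquad a^\iota_{pm}\equiv a_{pm}\ .$$
Inverting the matrix $(\sigma(\alpha))$ in the second, we find $a_{pm}^{\varphi\sigma}\equiv(a_m^\sigma)^p$. Hence
$$(a_m^\sigma-a_m)^p\in\mathfrak{p}R\qquad\text{whenever }\varphi\sigma=\iota\ .$$
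For each $\sigma$, Chebotarev's theorem supplies infinitely many such $\mathfrak{p}$. A nonzero $b\in R$ is nilpotent modulo only finitely many $\mathfrak{p}$, since $R[1/b]$ is a finitely generated domain of characteristic zero. So $a_m^\sigma=a_m$, which proves \eqref{eqh}.

Next we show that $K=\QQ$. Suppose that $\sigma\neq\iota$. By \eqref{eqh}, $\tau^\sigma-\tau^\iota$ is constant. So the image of $(\tau^\iota,\tau^\sigma)$ is not Zariski dense in the product of the two quadrics. This image is $\Gamma_0$-invariant, and therefore $\Gamma_0$ is not Zariski dense in $SO(V^\iota)\times SO(V^\sigma)$. Both projections are dense by Lemma \ref{lemdense}, and $\mathfrak{so}_{n+2}$ is simple. By Goursat's lemma, the complex Lie algebra of the closure is the graph of an isomorphism, which matches the two operators $L_\kappa$.

Every automorphism of $\mathfrak{so}_{n+2}$ comes from $O_{n+2}$, except for triality when $n=6$. Triality is excluded because $L_\kappa^2$ is nonzero on both spaces but vanishes in the half-spin representations. Thus $V^\iota\otimes\CC$ and $V^\sigma\otimes\CC$ are isomorphic on a subgroup of finite index in $\Gamma_0$. Then $\sigma$ and $\iota$ agree on its trace field, which is $K$ by minimality. This is a contradiction.

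So $V$ is rational. By \eqref{eqtau} and \eqref{eqh}, the period map is $2\pi\imath\,\tau_i=\log q_i+c_i^\iota$. Letting $z\to0$ shows that the positive orthant lies in the cone of $\DD^\iota$. The morphism $X'\to\mathcal{S}$ of Theorem \ref{thPF} is locally biholomorphic near $o$, so it is dominant and generically finite. Hence the $z_j$ are algebraic over the function field of $\mathcal{S}$, and the mirror map is modular.

Finally, \eqref{eqh} says that the vector $b$ in the proof of Lemma \ref{lemdiff} is constant. The constant matrix $\exp(b\cdot x)$ thus carries the line of $\varpi$ to the Hodge line. Both lines are $\Gamma$-equivariant and sweep out open subsets of the quadric. So this unipotent matrix centralizes $\Gamma$ projectively, and it is the identity by Lemma \ref{lemdense}.
\end{proof}

\begin{remark}
Both alternatives occur. A gauge transformation $\exp(b\cdot x)$, with $b_i\in\OO$ and $b(0)=0$, preserves the monodromy and moves the line of $\varpi$. So at most one choice of $b$ gives an integral mirror map. Irreducibility is needed to exclude examples such as $z=q$.
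\end{remark}

We end with two consequences. The first recovers the K3 surfaces. The second is a counterpart of the genus zero restriction in mirror-moonshine.

\begin{corollary}
Let $z(q)$ be an irreducible integral mirror map of K3 type in $n\geq3$ variables.
\begin{enumerate}
\item If $n\leq17$, then $\tau$ is the period map of a family of K3 surfaces polarized by a lattice of rank $20-n$, over a generically finite cover of $X$.
\item Suppose that $n$ is odd and that the ratios of the coefficients of $Q(d\log q)$ are rational in $z$. Then $\tau$ defines a dominant rational map from $\mathbb{A}^n$ to $O^+(T)\backslash\DD$, for a lattice $T\subset V$. Consequently $n\leq107$, and for $n\geq21$ the lattice $T$ belongs, up to scaling, to a finite list.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The space $V$ embeds in the rational K3 lattice, since the signatures allow it and the codimension is at least three. Polarize by the lattice orthogonal to $V$. The moduli space of such surfaces is birational to an arithmetic quotient of $\DD$ \cite{Dol}. Add a level structure and pull back the universal family.

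(2) By Liouville's theorem, the branches of $\tau$ over a Zariski open subset of $\mathbb{A}^n$ differ by projective orthogonal transformations. As $n$ is odd, these lie in $SO(V\otimes\CC)$. They form a group containing $\Gamma_0$ with finite index. Each element normalizes a Zariski dense group of rational points, so it is rational, because $SO_{n+2}$ is adjoint. The sum $T$ of the finitely many translates of a $\Gamma_0$-stable lattice is then stable under the whole group. Thus $O^+(T)\backslash\DD$ is unirational. By Ma's theorem \cite[Theorem 1.1]{Ma}, this variety is of general type when $n\geq108$, and also when $n\geq21$ outside finitely many lattices up to scaling.
\end{proof}

\section{Generalizations}
\label{secgen}

We turn to Calabi-Yau threefolds, where $C$ is a cubic and $G=Sp_{2n+2}$. Here the period domain is not hermitian, and the role of modularity is played by Theorem \ref{thrigid}.

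\begin{theorem}
For every $n\geq5$, the Liouville condition holds on a nonempty Zariski open set of cubic forms in $n$ variables. This set contains
$$C=abc+b\sum u_k^2+a\sum v_l^2$$
whenever both sums are nonempty. An irreducible Calabi-Yau system with such a cubic is rigid, has an integral holomorphic solution, and is a direct factor of a polarized variation of $\ZZ$-Hodge structure.
\end{theorem}
\begin{proof}
Exactness of \eqref{eqL} is an open condition on cubics with nonzero Hessian. So by Theorem \ref{thrigid} it suffices to treat the displayed form, whose Hessian is nonzero at $a=b=c=1$, $u=v=0$. Use the same letters for the dual variables. The ideal $I$ contains the monomials
$$a^2,\ b^2,\ c^2,\ au_k,\ bv_l,\ cu_k,\ cv_l,\ u_kv_l,\ u_ku_{k'},\ v_lv_{l'}\qquad(k\neq k',\ l\neq l')$$
and the binomials $u_k^2-2ac$ and $v_l^2-2bc$. The quotient of $S$ by these is spanned in degree two by the $n$ elements $ab$, $ac$, $bc$, $bu_k$, $av_l$. It is spanned in degree three by $abc$, and vanishes in degree four. So these quadrics generate $I$.

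Let $\phi:I\to A$ be $S$-linear and lower degrees by two. Each monomial shares a variable with another one, so $\phi$ kills them all by \eqref{eqrule}. It then kills the binomials, by the relations
\begin{align*}
v_1(u_k^2-2ac)&=u_k(u_kv_1)-2a(cv_1)\ ,\\
u_1(v_l^2-2bc)&=v_l(u_1v_l)-2b(cu_1)\ .
\end{align*}
Lemma \ref{lemcrit} completes the proof.
\end{proof}

\begin{example}
Schoen's threefold \cite{Sco} is a fiber product of two rational elliptic surfaces. If $y$ and $y'$ are classes on the two factors and $F$ is the fiber class, its intersection form is $3y^2(y'\cdot F)+3(y\cdot F)y'^2$. Over $\CC$ this is the displayed cubic with eight $u$'s and eight $v$'s.
\end{example}

Some condition on the cubic is necessary. Tensor a system of K3 type with any irreducible second order equation in a new variable, normalized to have trace zero and maximal unipotent monodromy at the origin. The result is a system of type $t_0Q(t_1,\ldots,t_{n-1})$, and it retains all the accessory parameters of that equation.

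Two questions remain for threefold systems satisfying the Liouville condition. Simpson's conjecture on rigid local systems \cite{Si2} predicts that they come from geometry. Theorem \ref{thmod} suggests that the mirror map attached to the Hodge line is integral exactly when a subgroup of finite index in the monodromy has rational traces. Our proofs of the corresponding K3 statements use Kuga-Satake varieties, for which no substitute is known in weight three.

\begin{thebibliography}{GHHPS}

\bibitem[And]{And} Y. Andr\'e, \textit{G-Functions and Geometry}, Aspects of Mathematics E13, Vieweg (1989).

\bibitem[Ara]{Ara} D. Arapura, \textit{Higgs Bundles, Integrability, and Holomorphic Forms}, Motives, Polylogarithms and Hodge Theory, Part II, International Press (2002).

\bibitem[BDDM]{BDDM} D. Brotbek, G. Daskalopoulos, Y. Deng and C. Mese, \textit{Pluriharmonic Maps into Buildings and Symmetric Differentials}, arXiv:2206.11835.

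\bibitem[Bor]{Bor} A. Borel, \textit{Some Metric Properties of Arithmetic Quotients of Symmetric Spaces and an Extension Theorem}, J. Differential Geom. 6 (1972).

\bibitem[CKS]{CKS} E. Cattani, A. Kaplan and W. Schmid, \textit{Degeneration of Hodge Structures}, Ann. of Math. 123 (1986).

\bibitem[CS]{CS} K. Corlette and C. Simpson, \textit{On the Classification of Rank-Two Representations of Quasiprojective Fundamental Groups}, Compos. Math. 144 (2008).

\bibitem[Del]{Del} P. Deligne, \textit{Un Th\'eor\`eme de Finitude pour la Monodromie}, Discrete Groups in Geometry and Analysis, Birkh\"auser (1987).

\bibitem[Dlg]{Dlg} E. Delaygue, \textit{Criterion for the Integrality of the Taylor Coefficients of Mirror Maps in Several Variables}, arXiv:1108.4352.

\bibitem[Dol]{Dol} I. Dolgachev, \textit{Mirror Symmetry for Lattice Polarized K3 Surfaces}, J. Math. Sci. 81 (1996).

\bibitem[Dor]{Dor} C. F. Doran, \textit{Picard-Fuchs Uniformization: Modularity of the Mirror Map and Mirror-Moonshine}, arXiv:math/9812162.

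\bibitem[EG]{EG} H. Esnault and M. Groechenig, \textit{Cohomologically Rigid Local Systems and Integrality}, Selecta Math. 24 (2018).

\bibitem[GHHPS]{GHHPS} S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano and N. Sheridan, \textit{Integrality of Mirror Maps and Arithmetic Homological Mirror Symmetry for Greene-Plesser Mirrors}, arXiv:2312.01949.

\bibitem[Huy]{Huy} D. Huybrechts, \textit{Lectures on K3 Surfaces}, Cambridge University Press (2016).

\bibitem[IE]{IE} A. Iarrobino and J. Emsalem, \textit{Some Zero-Dimensional Generic Singularities; Finite Algebras Having Small Tangent Space}, Compos. Math. 36 (1978).

\bibitem[Igu]{Igu} J. Igusa, \textit{Theta Functions}, Springer-Verlag (1972).

\bibitem[Kat]{Kat} N. Katz, \textit{Nilpotent Connections and the Monodromy Theorem}, Publ. Math. IH\'ES 39 (1970).

\bibitem[Kli]{Kli} B. Klingler, \textit{Symmetric Differentials, K\"ahler Groups and Ball Quotients}, Invent. Math. 192 (2013).

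\bibitem[KP]{KP} C. Klevdal and S. Patrikis, \textit{G-Rigid Local Systems Are Integral}, arXiv:2009.07350.

\bibitem[LY]{LY} B. Lian and S.-T. Yau, \textit{Arithmetic Properties of Mirror Map and Quantum Coupling}, Comm. Math. Phys. 176 (1996).

\bibitem[Ma]{Ma} S. Ma, \textit{On the Kodaira Dimension of Orthogonal Modular Varieties}, Invent. Math. 212 (2018); arXiv:1701.03225.

\bibitem[Mo1]{Mo1} T. Mochizuki, \textit{Asymptotic Behaviour of Tame Nilpotent Harmonic Bundles with Trivial Parabolic Structure}, J. Differential Geom. 62 (2002); arXiv:math/0212232.

\bibitem[Mo2]{Mo2} T. Mochizuki, \textit{A Characterization of Semisimple Local System by Tame Pure Imaginary Pluri-Harmonic Metric}, arXiv:math/0402122; incorporated in Mem. Amer. Math. Soc. 185 (2007).

\bibitem[MS]{MS} H. Movasati and K. M. Shokri, \textit{Modular-Type Functions Attached to Calabi-Yau Varieties: Integrality Properties}, arXiv:1306.5662.

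\bibitem[Nor]{Nor} M. Nori, \textit{Algebraic Cycles and Hodge Theoretic Connectivity}, Invent. Math. 111 (1993).

\bibitem[Sai]{Sai} M. Saito, \textit{Mixed Hodge Modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem[Sch]{Sch} W. Schmid, \textit{Variation of Hodge Structure: The Singularities of the Period Mapping}, Invent. Math. 22 (1973).

\bibitem[Sco]{Sco} C. Schoen, \textit{On Fiber Products of Rational Elliptic Surfaces with Section}, Math. Z. 197 (1988).

\bibitem[Si1]{Si1} C. Simpson, \textit{Harmonic Bundles on Noncompact Curves}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Si2]{Si2} C. Simpson, \textit{Higgs Bundles and Local Systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[SY]{SY} T. Sasaki and M. Yoshida, \textit{Linear Differential Equations Modeled after Hyperquadrics}, T\^ohoku Math. J. 41 (1989).

\bibitem[vS]{vS} D. van Straten, \textit{Calabi-Yau Operators}, arXiv:1704.00164.

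\bibitem[Zag]{Zag} D. Zagier, \textit{Integral Solutions of Ap\'ery-Like Recurrence Equations}, Groups and Symmetries, CRM Proc. Lecture Notes 47 (2009).

\bibitem[Zuo]{Zuo} K. Zuo, \textit{Kodaira Dimension and Chern Hyperbolicity of the Shafarevich Maps for Representations of $\pi_1$ of Compact K\"ahler Manifolds}, J. Reine Angew. Math. 472 (1996).

\end{thebibliography}

\end{document}
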